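\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rmk}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\ty}{\mathfrak t}
\newcommand{\rb}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Galois conjugation and Serre's conjecture mod $pq$]{Galois conjugation, congruences mod $p$, and Serre's conjecture mod $pq$}
\author{Claude}
\date{Autonomous unpublished manuscript}


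\begin{document}

\begin{abstract}
We prove that Galois conjugation and congruences modulo a single prime $p$ together connect all newforms with given inertial types away from $p$. We deduce that the Galois orbit form of Serre's conjecture mod $pq$ holds up to transitive closure, under the usual Taylor--Wiles hypothesis.
\end{abstract}

\maketitle

\section{Introduction.}

A newform has a residual Galois representation at every prime of its coefficient field. Since the proof of Serre's conjecture (\cite{KW}, \cite{Ki}) we know which irreducible representations occur one at a time, but we know very little about which of them occur together. Mazur and Ribet asked when a mod $p$ and a mod $q$ representation come from the same newform, and Khare and Kiming \cite{KK} conjectured that all obstructions are local. If the primes above $p$ and $q$ are allowed to vary, this says that Galois orbits of newforms are as well mixed as local invariants permit. It is thus a relative of Maeda's conjecture and its extensions to higher level (see \cite{HM}, \cite{DPT}).

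We prove an unconditional mixing statement of this kind. Let $p$ be any prime. In Section \ref{sec2} we show that {\it any two newforms with the same inertial types away from $p$ are joined by a finite chain in which each step is a Galois conjugation or a congruence mod $p$} (Theorem \ref{main}). In Section \ref{sec3} we deduce that a mod $p$ and a mod $q$ representation which satisfy the local conditions of \cite{KK} and the Taylor--Wiles hypothesis are joined by a chain of simultaneously modular mod $p$ and mod $q$ representations (Theorem \ref{pq}). We do not prove the conjecture itself, which asks for a chain with one link.

Chains of congruences go back to Mazur's theorem that the Hecke algebra of weight 2 and prime level has connected spectrum \cite{Ma}. They have been constructed in great generality by Dieulefait \cite{Di}, and by Dieulefait and Pacetti \cite{DP}, who proposed them as a substitute for the conjecture of \cite{KK}. Those chains use congruences modulo auxiliary primes which cannot be prescribed. Here one prime, chosen in advance, is enough, and no ramification is added away from it. So the work has to be done by Galois conjugation, which we cannot compute. We show instead that a Galois stable union of congruence classes would have a trace formula of its own, and that only the whole family can have one.

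\subsection{Notation.}
The prime $p$ is fixed and may be 2. We regard $\overline\Q$ as a subfield of $\C$ and choose embeddings $\iota_\ell\colon\overline\Q\hookrightarrow\overline\Q_\ell$. A `newform' is a normalized cuspidal newform of weight $k\ge2$, of any level and character. We write:
$$\begin{array}{lll}
a_n(f),\ \varepsilon_f & : & \mbox{the Fourier coefficients and the character of $f$}\\
\pi_f=\otimes_\ell\,\pi_{f,\ell} & : & \mbox{the unitary representation of $\GL_2(\mathbb A_{\rm fin})$ attached to $f$}\\
\rb_{f,\ell} & : & \mbox{the semisimple mod $\ell$ representation of $f$, via $\iota_\ell$}\\
\Gamma,\ K_\ell & : & \SL_2(\Z),\ \GL_2(\Z_\ell)\\
e(x) & : & \exp(2\pi ix)\\
P_k(t,n) & : & \mbox{the coefficient of $X^{k-2}$ in $(1-tX+nX^2)^{-1}$.}
\end{array}$$
Thus $P_{k+2}=tP_{k+1}-nP_k$, and a matrix $g$ has trace $P_k(\tr g,\det g)$ on $\Sym^{k-2}$. Newforms $f$ and $g$ are {\it congruent} if $\rb_{f,p}\cong\rb_{g,p}$. For a set $Y$ of newforms, $Y_k$ is the subset of those of weight $k$.
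\smallskip

The {\it type} of $f$ at $\ell$ is the restriction to inertia of its Weil--Deligne representation, together with the monodromy operator. Two principal series $\pi(\mu_1,\mu_2)$ have the same type when the unordered pairs $\{\mu_1,\mu_2\}$ agree on $\Z_\ell^\times$. Two discrete series have the same type when they differ by an unramified twist. For $\sigma\in G_\Q$, the types of $f^\sigma$ and the restrictions $\pi_{f^\sigma,\ell}|_{K_\ell}$ are the conjugates under $\sigma$ of those of $f$. We use freely that every $\pi_{f,\ell}$ is tempered.

\section{Galois conjugation and congruences mod \texorpdfstring{$p$}{p}.}\label{sec2}

Let $\ty=(\ty_\ell)_{\ell\ne p}$ be the collection of types away from $p$ of some newform, and let $N$ be the product of the primes at which $\ty$ is ramified. Let $\X(\ty)$ be the set of all newforms with these types; the weight and the component at $p$ are unrestricted. Put
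$$\X=\bigcup_{\sigma\in G_\Q}\X(\ty^\sigma),\qquad \cR=\{\rb_{f,p}\mid f\in\X\}.$$
Call a subset $Y\subseteq\X$ {\it stable} if it is a union of congruence classes of $\X$ and if, for each level, only finitely many $f\in Y$ of that level have a Galois conjugate outside $Y$. The complement of a stable set is stable. Our aim is to show that the only stable sets are $\emptyset$ and $\X$.

\subsection{Newforms and cohomology.}

We first collect the standard facts that we need.

\subsubsection{Types.}\label{types}
By Henniart \cite{He} there is a virtual smooth representation $\Lambda(\ty)$ of $K_N=\prod_{\ell\mid N}K_\ell$ with the following property. For an irreducible generic representation $\pi$ of $\prod_{\ell\mid N}\GL_2(\Q_\ell)$, the number $\dim(\pi\otimes\Lambda(\ty))^{K_N}$ is 1 if $\pi$ has type $\ty$, and 0 otherwise. (For a special type one takes a twist of $\mathrm{St}-\mathbf 1$, with $\mathrm{St}$ the Steinberg representation of $\GL_2(\F_\ell)$.) The number is also 0 or 1 for any $\pi$ induced from a character of the Borel subgroup, since such a $\pi$ has the same restriction to $K_N$ as an irreducible principal series.

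\subsubsection{Some supercuspidal types at $p$.}\label{sc}
Let $U=1+p^2M_2(\Z_p)$. Choose $A\in M_2(\F_p)$ with no eigenvalue in $\F_p$, and let $\eta_0$ be the character $1+p^2x\mapsto e(\tr(Ax)/p)$ of $U$. Let $\Theta$ be the set of irreducible constituents of $\Ind_U^{K_p}\eta_0$. Every extension of $\vartheta\in\Theta$ to $\Q_p^\times K_p$ induces compactly to an irreducible supercuspidal representation (\cite{BH}, \S15). Hence, for irreducible $\pi$, the dimension of $(\pi\otimes\vartheta)^{K_p}$ is 1 if $\pi$ has a certain supercuspidal type depending on $\vartheta$, and 0 otherwise.

No conjugate of $A$ is triangular. So on the upper unipotent subgroup $\Z_p$ of $K_p$, the representation $\vartheta$ is a sum of characters of exact order $p^3$. These occur with equal multiplicities, as the diagonal torus permutes them transitively. Therefore the restriction of $\tr\vartheta/\dim\vartheta$ to the unipotent elements of $K_p$ does not depend on $\vartheta\in\Theta$.

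\subsubsection{Cohomology.}
Let $\Delta$ be the semigroup of integral $2\times2$ matrices with positive determinant prime to $Np$, and let $\T$ be the Hecke ring of $(\Gamma,\Delta)$. Two forms in $\X$ are congruent exactly when they give the same homomorphism $\T\to\overline\F_p$.

Let $\Lambda$ be a smooth finite-dimensional representation of $K=K_N\times K_p$. Then $V=\Sym^{k-2}\otimes\Lambda$ is a $\Delta$-module. Put $m(\pi,\Lambda)=\dim(\otimes_{\ell\mid Np}\pi_\ell\otimes\Lambda)^K$. The Eichler--Shimura isomorphism and the description of the boundary cohomology (see \cite{Ha}) give, in the Grothendieck group of $\T$-modules,
\begin{multline}\label{ES}
[H^1(\Gamma,V)]-[H^0(\Gamma,V)]\\
=2\sum_f m(\pi_f,\Lambda)[f]+\sum_I m(I,\Lambda)[I]-2\sum_\chi m(\chi\circ\det,\Lambda)[\chi].
\end{multline}
Here $f$ runs over the newforms of weight $k$, and $I$ over certain representations induced from characters of the Borel subgroup. The last sum is over certain characters $\chi$ and is present only for $k=2$. All of these are unramified outside $Np$.

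\subsection{Preliminary lemmas}

The first lemma is a weak form of the Eichler--Selberg formula. A much more precise one is in \cite{Po}.

\begin{lemma}\label{lef}
For each $T\in\T$ there is an element $\sum a_\delta[\delta]$ of $\frac1{12}\Z[\Delta]$ such that
$$\tr(T\mid H^1(\Gamma,V))-\tr(T\mid H^0(\Gamma,V))=\sum_\delta a_\delta\tr(\delta\mid V)$$
for every finite-dimensional $\Delta$-module $V$ in characteristic $0$.
\end{lemma}
\begin{proof}
Let $T$ be a double coset. The commutator subgroup $\Gamma'$ of $\Gamma$ is free of rank 2 and has index 12. Twelve times the left hand side is the corresponding expression for the operator $\mathrm{res}\circ T\circ\mathrm{cor}$ on the cohomology of $\Gamma'$, which is the cohomology of the complex $V\to Z^1(\Gamma',V)\cong V^2$.

Write $T=\coprod\delta_i\Gamma'$, and $\gamma\delta_i=\delta_{\gamma(i)}\gamma_i$ for $\gamma\in\Gamma'$, with $\gamma_i\in\Gamma'$. The operator is induced by the map of complexes which is $\sum\delta_i$ on $V$ and sends a cocycle $x$ to $\gamma\mapsto\sum\delta_{\gamma(i)}x(\gamma_i)$. Expressing the $\gamma_i$ as words in the generators, we see that this map is given by matrices over $\Z[\Delta]$ which do not depend on $V$. Now take traces.
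\end{proof}

The next lemma is a version with types of well-known facts (cf.\ \cite{AS}, \cite{S1}). Like everything above, it applies to each conjugate of $\ty$.

\begin{lemma}\label{count}
The set $\cR$ is finite. For each $f\in\X(\ty)$ there is an integer $d>0$ such that for all $k\ge2$
$$2\sum_g\dim(\pi_{g,p}\otimes\eta_0)^U=d\,(k-1),$$
where $g$ runs over the forms in $\X(\ty)_k$ congruent to $f$. In particular $f$ is congruent to forms in $\X(\ty)$ of every weight and of bounded level.
\end{lemma}
\begin{proof}
For a homomorphism $\lambda\colon\T\to\overline\F_p$, let $\chi_\lambda(V)=\dim H^1(\Gamma,V)_\lambda-\dim H^0(\Gamma,V)_\lambda$, the subscript denoting the part on which the eigenvalues of $\T$ reduce to $\lambda$. Let $\Lambda$ and $\eta$ be smooth finite-dimensional representations of $K_N$ and $U$, and take
$$V=\Sym^{k-2}\otimes\Lambda\otimes\Ind_U^{K_p}\eta=\Lambda\otimes\Ind_U^{K_p}(\Sym^{k-2}\otimes\eta)$$
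over a large finite extension of $\Q_p$. Lattices in the factors give a lattice in $V$. As $U$ is a pro-$p$ group, its reduction $\overline V$ has a filtration with $(k-1)\dim\eta$ quotients, each isomorphic to $\overline\Lambda\otimes\Ind_U^{K_p}\mathbf 1$. The group $\Gamma(p^2)$ is free, so by Shapiro's lemma none of these modules has cohomology in degree $\ge2$. The long exact sequences give
$$\chi_\lambda(V)=\chi_\lambda(\overline V)=(k-1)\dim\eta\cdot\chi_\lambda(\overline\Lambda\otimes\Ind_U^{K_p}\mathbf 1).$$
By linearity this holds for $\Lambda=\Lambda(\ty)$. Call the last factor $d_\lambda$ in that case. It vanishes for all but finitely many $\lambda$.

Suppose that $\lambda$ comes from $f\in\X(\ty)_k$. The group $U\cap\SL_2(\Q_p)$ acts non-trivially on $\pi_{f,p}$. So there is an irreducible $\eta$, not factoring through the determinant, with $(\pi_{f,p}\otimes\eta)^U\ne0$. For this $\eta$ the last sum in \eqref{ES} vanishes. The other coefficients are $\ge0$ by \ref{types}, and that of $f$ is positive. Hence $d_\lambda>0$, and it follows that $\cR$ is finite. Finally take $\eta=\eta_0$ and any $k$. By \ref{sc} only the first sum in \eqref{ES} survives, and we get the formula with $d=d_\lambda$.
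\end{proof}

\begin{lemma}\label{twist}
A non-empty stable set $Y$ meets $\X(\ty)$, and is preserved by twisting with Dirichlet characters of $p$-power conductor.
\end{lemma}
\begin{proof}
By Lemma \ref{count}, any congruence class in $Y$ contains forms $f$ of bounded level and arbitrarily large weight $k$. For large $k$ all conjugates of $f$ lie in $Y$, and one of them lies in $\X(\ty)$.

In particular the complex conjugate $f^c=f\otimes\varepsilon_f^{-1}$ lies in $Y$. Choose $g\in\X$ congruent to $f^c$, of weight $k+1$ and bounded level. For large $k$ we have $g^c\in Y$. Let $\omega$ be the mod $p$ cyclotomic character. Comparing determinants gives $\overline\varepsilon_g^{\,-1}=\overline\varepsilon_f\,\omega$, so
$$\rb_{g^c,p}\cong\rb_{f^c,p}\otimes\overline\varepsilon_f\,\omega\cong\rb_{f,p}\otimes\omega .$$
Thus the set of residual representations of $Y$ is preserved by twisting with $\omega$. A character of $p$-power conductor reduces to a power of $\omega$, and twisting with it does not change the types away from $p$.
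\end{proof}

\subsection{A trace formula for stable sets}

A {\it cuspidal function} on $K_p$ will mean a $\overline\Q$-linear combination of characters of irreducible smooth representations with no non-zero vector fixed by the upper unipotent subgroup. This set of representations is Galois stable, so the cuspidal functions are spanned by those with values in $\Z$. For a locally constant class function $\psi$ on $K_p$ put $m_f(\psi)=\tr\pi_{f,p}(\psi)$, where $K_p$ has volume 1. Thus $m_f(\tr\vartheta)=\dim(\pi_{f,p}\otimes\vartheta)^{K_p}$.

\begin{prop}\label{trace}
Let $Y$ be stable, let $\varphi$ be a cuspidal function, and let $n\ge1$ be prime to $Np$. There are algebraic numbers $c_\varphi(t,n)$ such that for all $k\ge2$
$$\sum_{f\in Y\cap\X(\ty)_k}m_f(\varphi)\,a_n(f)=\sum_{t\in\Z,\ t^2\le4n}c_\varphi(t,n)\,P_k(t,n).$$
The number $c_\varphi(t,n)$ is linear in $\varphi$, and is zero if $\varphi$ vanishes on all elements of trace $t$ and determinant $n$.
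\end{prop}
\begin{proof}
We write the left hand side as a $p$-adic integral. We then locate the support of the measure by playing $p$-adic against archimedean size, as in the rationality criterion of Borel and Dwork \cite{Dw}.
\smallskip

\noindent{\it The measure.} Let $\mathcal O$ be the ring of integers of a large finite extension of $\Q_p$. As $\cR$ is finite, there is $T\in\T\otimes\mathcal O$ whose eigenvalue $T(f)$ reduces to 1 for $f\in Y$ and to 0 for $f\in\X\setminus Y$. Then $T(f)^{p^j}$ tends to $1_Y(f)$ as $j\to\infty$.

Let $\psi=\varphi\cdot\xi(\tr,\det)$, with $\xi$ locally constant on $\Z_p\times\Z_p^\times$. The integral of $\varphi$ over each coset of the upper unipotent subgroup is zero, and on upper triangular matrices $\xi(\tr,\det)$ is constant on such cosets. So $\psi$ has trace zero on every representation induced from a character of the Borel subgroup. If $\xi=1$ it also has trace zero on every $\chi\circ\det$. Assume that $k\ge3$, or that $k=2$ and $\xi=1$.

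Let $\ty'$ be a conjugate of $\ty$. Apply \eqref{ES} and Lemma \ref{lef}, extended by linearity, to the operator $T^{p^j}T_n$ and the class function $\tr\Lambda(\ty')\otimes\psi$. This gives
$$\sum_{f\in\X(\ty')_k}m_f(\psi)\,T(f)^{p^j}a_n(f)=\int_{K_p}\psi(g)P_k(\tr g,\det g)\,d\mu_j(g),$$
where $\mu_j$ is a finitely supported measure with values in $\frac1{24}\mathcal O$, independent of $\psi$ and $k$. The measures on $K_p$ with values in $\frac1{24}\mathcal O$ form a compact metrizable space for the weak topology. Passing to a subsequence, we get such a measure $\mu_{\ty'}$ with
\begin{equation}\label{meas}
\sum_{f\in Y\cap\X(\ty')_k}m_f(\psi)\,a_n(f)=\int_{K_p}\psi(g)P_k(\tr g,\det g)\,d\mu_{\ty'}(g).
\end{equation}

We claim that the image of $\varphi\mu_\ty$ under $(\tr,\det)$ is supported on the points $(t,n)$ with $t\in\Z$ and $t^2\le4n$. This implies the proposition, with $c_\varphi(t,n)$ the mass at $(t,n)$. Indeed, the masses are algebraic because the $P_k$ span the polynomials in $t$. If $\varphi$ vanishes on the fibre over $(t,n)$, then by compactness it vanishes over a neighbourhood of $(t,n)$, and the mass is zero.

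The functions on the Galois orbit of $\ty$ are spanned by the Galois equivariant functions $w$ with values in the algebraic integers. So it suffices to prove the claim for the image $\nu$ of $\varphi\sum_{\ty'}w(\ty')\mu_{\ty'}$, where $w$ is such a function and $\varphi$ has values in $\Z$.
\smallskip

\noindent{\it The determinant.} Let $\chi$ be a Dirichlet character of $p$-power conductor, viewed on $\Z_p^\times$. We have $a_n(f\otimes\chi)=\chi(n)a_n(f)$ and $m_{f\otimes\chi}(\psi\cdot\chi\circ\det)=m_f(\psi)$. Use coordinates $(t,d)$ on $\Z_p\times\Z_p^\times$. By Lemma \ref{twist} and \eqref{meas}, the measure $(\chi(d)-\chi(n))P_k(t,d)\,\nu$ is zero for $k\ge3$. As $tP_3-P_4=d$ is a unit, $(\chi(d)-\chi(n))\nu=0$ for all $\chi$. So $\nu$ is supported on $d=n$, and we regard it as a measure in $t\in\Z_p$.
\smallskip

\noindent{\it The trace.} Fix $m$ with $p^{m/2}>3n$, and a ball $B=a+p^m\Z_p$ with $a\in\Z$. Put
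$$s(k)=\int_BP_k(t,n)\,d\nu(t).$$
By \eqref{meas}, for $k\ge3$ this is the sum of $w(\ty')m_f(\psi)a_n(f)$ over $f\in Y_k$, where $\ty'$ is the type of $f$ and $\psi=\varphi\cdot1_B(\tr)$. Only forms of bounded level contribute. So for $k\ge k_1$, say, the sum is Galois invariant. It follows that the $s(k)$ with $k\ge k_1$ are rational numbers with a common denominator. Deligne's bound gives $|s(k)|\ll k\,n^{k/2}$.

By the pigeonhole principle there are integers $b,c$, not both zero, with $|b|,|c|\le p^{m/2}$ and $ba\equiv c\pmod{p^m}$. Necessarily $b\neq0$. Let $L$ be the operator on sequences given by
$$(Ls)(k)=b\,s(k+2)-c\,s(k+1)+bn\,s(k).$$
The recurrence for $P_k$ gives
$$(L^Js)(k)=\int_B(bt-c)^JP_{k+J}(t,n)\,d\nu(t).$$
For fixed $k\ge k_1$ these are rational numbers with a common denominator, and
$$|(L^Js)(k)|_p\ll p^{-mJ},\qquad |(L^Js)(k)|\ll J\,(3n\,p^{m/2})^J .$$
By the choice of $m$ they vanish for large $J$. Choose $J_0$ such that $(L^Js)(k)=0$ for $k=k_1,k_1+1$ and all $J\ge J_0$. As $b\ne0$, induction on $k$ gives the same for all $k\ge k_1$.

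So the measure $(bt-c)^{J_0}\nu|_B$ kills $P_k(t,n)$ for all large $k$. Since $n$ is a unit, the sequence of functions $P_k(\cdot,n)$ on $\Z_p$ is purely periodic modulo each power of $p$. The measure therefore kills all polynomials, and is zero by Mahler's theorem. Hence $\nu|_B$ is either zero or a point mass at the rational number $t_0=c/b$.

In the second case $s(k)$ is a non-zero multiple of $P_k(t_0,n)$. As $P_k(t,n)\in\Z[t]$ is monic of degree $k-2$, the bound on denominators forces $t_0\in\Z$. The bound $|s(k)|\ll kn^{k/2}$ forces $t_0^2\le4n$. This proves the claim.
\end{proof}

Fix $\vartheta\in\Theta$ from now on, and put
$$\cZ=\{f\in\X(\ty)\mid m_f(\tr\vartheta)=1\}.$$
The forms in $\cZ$ have a prescribed type at every prime, including $p$. So they share one level and one character, and their weights have one parity. We call the weights of that parity {\it admissible}.

\begin{lemma}\label{density}
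If $Y$ is stable and non-empty, then $\#(Y\cap\cZ_k)\gg k$ for large admissible $k$.
\end{lemma}
\begin{proof}
For $\vartheta'\in\Theta$ let $n_k(\vartheta')$ be the sum of $m_f(\tr\vartheta')$ over $f\in Y\cap\X(\ty)_k$. By Lemmas \ref{count} and \ref{twist}, $\sum_{\vartheta'}n_k(\vartheta')\gg k$. For admissible $k$ only those $\vartheta'$ contribute on which $-1$ acts by the same sign as on $\vartheta$. For these, the cuspidal function $\tr\vartheta'/\dim\vartheta'-\tr\vartheta/\dim\vartheta$ vanishes on the elements of trace $\pm2$ and determinant 1, by \ref{sc}. As $P_k(t,1)$ is bounded for $t=0,\pm1$, Proposition \ref{trace} gives
$$n_k(\vartheta')/\dim\vartheta'=n_k(\vartheta)/\dim\vartheta+O(1).$$
Hence $n_k(\vartheta)\gg k$.
\end{proof}

\subsection{Local parameters}

Let $\mathcal P$ be the set of primes at which the forms in $\cZ$ are principal series. It contains every $\ell\nmid Np$. For $\ell\in\mathcal P$ fix unitary characters $\mu_1,\mu_2$ with $\mu_i(\ell)=1$ that represent the type. Then $\pi_{f,\ell}$ is an unramified twist of $\pi(\mu_1u^{v_\ell},\mu_2)$ for some $u=u_\ell(f)$ on the unit circle $S^1$. Thus $f\in\cZ$ defines a point $u(f)$ of
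$$\Omega=\prod_{\ell\in\mathcal P}S^1 .$$
When $\mu_1=\mu_2$ the coordinate $u_\ell(f)$ is defined only up to inversion, and our functions and measures are understood to be invariant under inversion of that coordinate. Put $X_j(u)=u^j+u^{j-1}+\dots+u^{-j}$.

\subsubsection{Equidistribution.}\label{planch}
As $k\to\infty$ through admissible weights, $\#\cZ_k/k$ tends to a positive limit, and the points $u(f)$ with $f\in\cZ_k$ become equidistributed for a product measure $\mathbf m=\prod\mathbf m_\ell$ on $\Omega$. Here $\mathbf m_\ell$ is the normalized Plancherel measure of the type. It is absolutely continuous, and $\int X_j\,d\mathbf m_\ell=\ell^{-j}$ for $\ell\nmid Np$.

This is the Plancherel density theorem in the weight aspect (cf.\ \cite{S2}, \cite{Sh}). To obtain it in this form, use the Selberg trace formula
\begin{equation}\label{selberg}
\sum_{f\text{ of weight }k}\tr\pi_f(h)=\frac{k-1}{24}\bigl(h(1)+(-1)^kh(-1)\bigr)+O(1),
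\end{equation}
valid for a fixed test function $h$ supported where $\det\in\widehat\Z^\times$. Take $h=\prod h_\ell$, where the trace of $h_\ell$ is a given Laurent polynomial in $u_\ell$ on the prescribed type (a constant if $\ell\notin\mathcal P$) and is zero on the other tempered representations. Then apply the local Plancherel formula to $h_\ell(\pm1)$.

\subsubsection{Fourier coefficients at the cusps.}\label{whit}
For $f\in\cZ$ put
$$f^*(\tau)=\sum_{(n,Np)=1}a_n(f)e(n\tau).$$
All these forms lie on $\Gamma_1(M)$ for one integer $M$ dividing a power of $Np$. For $F\in S_k(\Gamma(M))$ and $\gamma\in\Gamma$ write
$$F|_k\gamma=\sum_{0<n\in M^{-1}\Z}\lambda_F(\gamma,n)\,n^{(k-1)/2}e(n\tau).$$
We need two facts.
\begin{itemize}
\item[(a)] For fixed $n$, the numbers $\lambda_{f^*}(\gamma,n)$ are bounded as $f$ runs over $\cZ$.
\item[(b)] For rational $r>0$ with $r^2\in M^{-1}\Z$ we have
$$\lambda_{f^*}(\gamma,r^2)=r\prod_\ell w_\ell(\gamma,r;u_\ell(f)).$$
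Here $w_\ell(\gamma,r;u)$ is a Laurent polynomial in $u$ independent of $f$, constant if $\ell\notin\mathcal P$. It is $O_\ell(|r|_\ell^{1/2})$ on an annulus around $S^1$ that depends only on $\ell$ and the type. For $\ell\nmid Np$ it equals $\ell^{-j}X_j(u)$, where $j=v_\ell(r)$.
\end{itemize}

Indeed, $\lambda_{f^*}(\gamma,n)=\sqrt n\prod_\ell W_\ell(\diag(n,1)\gamma^{-1})$, where $W_\ell$ is a Whittaker function of $\pi_{f,\ell}$. For $\ell\nmid Np$ it is the normalized spherical one. For $\ell\mid Np$ it is the one given by the characteristic function of $\Z_\ell^\times$ in the Kirillov model. The central character of $\pi_f$ is trivial on positive rationals, so for $n=r^2$ we may replace $\diag(n,1)$ by $\diag(r,r^{-1})$. A unitary unramified twist changes neither $|W_\ell|$ nor the restriction of $W_\ell$ to $\SL_2(\Q_\ell)$. We may thus assume that $\pi_{f,\ell}$ is a fixed discrete series or is $\pi(\mu_1u^{v_\ell},\mu_2)$.

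Now let $\kappa\in K_\ell$ and $v_\ell(x)=j$. Then $W_\ell(\diag(x,1)\kappa)$ vanishes for $j$ below a fixed bound, and is $\ell^{-j/2}$ times a Laurent polynomial in $u$ whose degree and coefficients are $O(1+|j|)$. For $\ell\nmid Np$ this is the usual explicit formula. For $\ell\mid Np$ it follows from \cite{JL}, \S\S2--3. The vector $W_\ell$ is fixed by an open subgroup independent of $u$, so only finitely many $\kappa$ matter. The Borel subgroup acts on the Kirillov model by the standard formulas, and the Weyl element acts on Mellin transforms through gamma factors. Each gamma factor is a Laurent polynomial in $u$ and $\ell^{-s}$ times an $L$-factor of degree at most 2. This gives (a) and (b).

\subsection{A Jacobi form}

Let $Y$ be stable and put
$$F_k=\sum_{f\in Y\cap\cZ_k}f^*\ \in S_k(\Gamma_1(M)),\qquad k\ge2 .$$
Proposition \ref{trace} describes $F_k$ at the cusp $\infty$. We now extend this description to all cusps and bound the coefficients. For the full space of level 1, the relation between the trace formula and forms of weight $3/2$ is due to Zagier (see \cite{Za}, \cite{EZ}).

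\begin{prop}\label{jacobi}
For each $\gamma\in\Gamma$ there are numbers $c_\gamma(t,n)$, indexed by $t,n\in M^{-1}\Z$ with $n>0$ and $t^2\le4n$, such that for all $k\ge2$
$$\lambda_{F_k}(\gamma,n)\,n^{(k-1)/2}=\sum_tc_\gamma(t,n)P_k(t,n).$$
Those with $t^2=4n$ are bounded, and for $X\ge1$
\begin{equation}\label{msq}
\sum_{n\le X}\ \sum_{t^2<4n}\frac{|c_\gamma(t,n)|^2}{4n-t^2}\ll X^{3/2}.
\end{equation}
\end{prop}
\begin{proof}
Put $c(t,n)=c_{\tr\vartheta}(t,n)$ if $(n,Np)=1$, and $c(t,n)=0$ otherwise. The $n$-th coefficient of $F_k$ is $\sum_tc(t,n)P_k(t,n)$, and it is $O(kn^{k/2})$ uniformly in $k$ and $n$. By the Clebsch--Gordan rule, $t^i=\sum_j\beta_{ij}n^jP_{i+2-2j}(t,n)$ with $\beta_{ij}\ge0$ and $\sum_j\beta_{ij}\le2^i$. So $\sum_tc(t,n)t^i\ll(i+2)\,n\,(2\sqrt n)^i$. Lagrange interpolation at the integers $|t|\le2\sqrt n$ now gives $c(t,n)\ll n^2(4\sqrt n)^{4\sqrt n}$. Hence
$$\phi(\tau,z)=\sum_{t,n}c(t,n)\,e(n\tau+tz)$$
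is holomorphic for $y=\operatorname{Im}\tau>0$ and $z\in\C$.
\smallskip

\noindent{\it Transformation laws.} Gegenbauer's expansion of the exponential function reads
\begin{equation}\label{geg}
e(tz)=\sum_{k\ge2}(k-1)P_k(t,n)\sum_{j\ge0}\frac{n^j(2\pi iz)^{k-2+2j}}{j!\,(k-1+j)!}.
\end{equation}
With $\partial=(2\pi i)^{-1}d/d\tau$ we get, as power series in $z$,
\begin{equation}\label{CK}
\phi(\tau,z)=\sum_{k\ge2}(k-1)\sum_{j\ge0}\frac{\partial^jF_k(\tau)\,(2\pi iz)^{k-2+2j}}{j!\,(k-1+j)!}.
\end{equation}
Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$ and $(x_1,x_2)\in\Z^2$ act in weight 2 and index 1:
\begin{align*}
(\phi|\gamma)(\tau,z)&=(c\tau+d)^{-2}\,e\Bigl(\frac{-cz^2}{c\tau+d}\Bigr)\,\phi\Bigl(\gamma\tau,\frac z{c\tau+d}\Bigr),\\
(\phi|(x_1,x_2))(\tau,z)&=e(x_1^2\tau+2x_1z)\,\phi(\tau,z+x_1\tau+x_2).
\end{align*}
This is an action of $\Gamma\ltimes\Z^2$ (\cite{EZ}, \S1). The inner sums in \eqref{CK} are Cohen--Kuznetsov series, whose formation commutes with $\Gamma$ (\cite{EZ}, \S3). That is, $\phi|\gamma$ is given by \eqref{CK} with $F_k|_k\gamma$ in place of $F_k$. In particular $\phi$ is invariant under $\Gamma_1(M)$.

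Because the frequencies $t$ are {\it integers}, $\phi$ is also invariant under $(0,1)$. It is therefore invariant under $(0,1)\left(\begin{smallmatrix}1&0\\M&1\end{smallmatrix}\right)=(M,1)$, and so under $M\Z^2$. It follows that every $\phi|\gamma$ is invariant under $\Gamma(M)\ltimes M\Z^2$.

We can thus expand $\phi|\gamma=\sum c_\gamma(t,n)e(n\tau+tz)$ over $t,n\in M^{-1}\Z$. Only $n>0$ occurs, as the $F_k$ are cusp forms. Invariance under $(M,0)$ says that $c_\gamma(t,n)$ depends only on $t$ mod $2M$ and on $D=4n-t^2$. Therefore the coefficients with $D=0$ are bounded, and those with $D\le-M^2$ vanish. For each $n$ only finitely many $t$ occur, and comparison of \eqref{geg} with \eqref{CK} gives the formula for $\lambda_{F_k}(\gamma,n)$.

By \ref{whit}(a) this coefficient is $O(k)$ for fixed $n$. So the rational function $\sum_tc_\gamma(t,n)(1-tx+nx^2)^{-1}$ has no pole in $|x|<n^{-1/2}$. Different $t$ give different poles, and hence $c_\gamma(t,n)=0$ for $t^2>4n$.
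\smallskip

\noindent{\it The mean square.} Put $h_{\gamma,t}(\tau)=\sum_nc_\gamma(t,n)e(D\tau/4)$. It depends only on $t$ mod $2M$ and is bounded as $y\to\infty$. Integrating first over $\operatorname{Re}z$ and then unfolding a Gaussian integral gives
$$\int_{\C/M(\Z\tau+\Z)}\bigl|(\phi|\gamma)(\tau,z)\bigr|^2\,y^2e^{-4\pi(\operatorname{Im}z)^2/y}\,\frac{d^2z}y=\frac M2\,y^{3/2}\sum_{t\bmod2M}|h_{\gamma,t}(\tau)|^2 .$$
The sum of the left hand side over $\gamma\in\Gamma(M)\backslash\Gamma$ is a $\Gamma$-invariant function of $\tau$. It is $O(y^{3/2})$ on the standard fundamental domain, so it is everywhere bounded by a multiple of the real analytic Eisenstein series $E(\tau,3/2)$. The constant term of that series is $O(y^{-1/2})$ for $y\le1$.

Integrating over $\operatorname{Re}\tau$ with $y=1/X$, we find that $\sum_{D\le X}|c_\gamma(t,n)|^2\ll X^2$ for each $t$, uniformly in $t$. Hence $\sum_{0<D\le4X}|c_\gamma(t,n)|^2/D\ll X$. Summing over the $O(\sqrt X)$ relevant values of $t$ gives \eqref{msq}.
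\end{proof}

\subsection{The connectedness theorem}

\begin{theorem}\label{main}
Let $p$ be any prime, and let $C$ be a non-empty proper subset of the finite set $\cR$. Then there are infinitely many newforms $f\in\X$, all of the same level, such that $\rb_{f,p}\in C$ and $\rb_{f^\sigma,p}\notin C$ for some $\sigma\in G_\Q$ depending on $f$.

Consequently, if two newforms $f$ and $g$ have the same type at every prime $\ell\ne p$, there are newforms
$$f=f_0,\ f_1,\ \dots,\ f_s=g$$
such that each $f_{i+1}$ is Galois conjugate to $f_i$ or congruent to $f_i$ mod $p$. They can be chosen so that their types away from $p$ are Galois conjugate to those of $f$.
\end{theorem}
\begin{proof}
The second assertion follows from the first on taking for $C$ the set of residual representations that can be reached from $f$ by a chain in $\X$. If the first assertion fails, then $\X=Y\sqcup Y'$ with $Y$ and $Y'$ stable and non-empty. We shall show that membership of $f\in\cZ$ in $Y$ is then governed, on average, by the non-vanishing at $u(f)$ of a function on $\Omega$ that is analytic in any finite set of variables. A zero-one law will give a contradiction. Objects attached to $Y'$ are marked with a prime.
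\medskip

\noindent{\it Step 1: The norm of $F_k$.} Let $\E_\gamma$ denote the average over $\Gamma(M)\backslash\Gamma$, and let $\mathcal F$ be the standard fundamental domain of $\Gamma$. We normalize the Petersson norm on $S_k(\Gamma(M))$ by
$$\|F\|^2=\frac{(4\pi)^{k-1}}{(k-2)!}\int_{\mathcal F}\E_\gamma\bigl|(F|_k\gamma)(\tau)\bigr|^2y^{k-2}\,d^2\tau .$$
Put $Q_k(x)=\frac1{(k-2)!}\int_x^\infty y^{k-2}e^{-y}dy$. Then $Q_k(x)\le\min(1,2^ke^{-x/2})$, and $Q_k(x)\to1$ as $k\to\infty$ for fixed $x$. The domain $\mathcal F$ lies between the strips of width 1 above $y=1$ and above $y=1/2$. Hence
\begin{equation}\label{strip}
\E_\gamma\sum_n|\lambda_F(\gamma,n)|^2Q_k(4\pi n)\ \le\ \|F\|^2\ \le\ \E_\gamma\sum_n|\lambda_F(\gamma,n)|^2Q_k(2\pi n).
\end{equation}
Let $\mathcal H$ be the Hilbert space of functions $v(\gamma,n)$ with $\|v\|^2=\E_\gamma\sum_n|v(\gamma,n)|^2<\infty$.

Write $t=2\sqrt n\cos\theta_t$ with $0\le\theta_t\le\pi$. For admissible $k$, Proposition \ref{jacobi} becomes
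$$\lambda_{F_k}=(k-1)v+R_k,\qquad R_k(\gamma,n)=\sum_{t^2<4n}\frac{2c_\gamma(t,n)}{\sqrt{4n-t^2}}\,\sin\bigl((k-1)\theta_t\bigr).$$
Here $v$ collects the terms with $t^2=4n$, and does not depend on the admissible weight $k$. It is supported on the rational squares $n=r^2$, where $v(\gamma,r^2)=b_\gamma(r)/r$ with $b_\gamma(r)$ bounded. So $v\in\mathcal H$.

For fixed $n$ the angles $\theta_t$ are at least $1/(2M\sqrt n)$ apart. The large sieve inequality (\cite{IK}, Theorem 7.7) gives
$$\sum_{H<k\le2H}|R_k(\gamma,n)|^2\ll(H+\sqrt n)\sum_{t^2<4n}\frac{|c_\gamma(t,n)|^2}{4n-t^2}.$$
With \eqref{msq} and the bound for $Q_k$ this yields
$$\sum_{H<k\le2H}\E_\gamma\sum_n|R_k(\gamma,n)|^2Q_k(2\pi n)\ll H^{5/2}.$$
The same holds for $Y'$. By \eqref{strip} there is thus an infinite sequence of admissible weights along which
\begin{equation}\label{tight}
\|F_k\|\le k\|v\|+O(k^{3/4}),\qquad\|F_k'\|\le k\|v'\|+O(k^{3/4}).
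\end{equation}
From now on $k\to\infty$ along this sequence.
\medskip

\noindent{\it Step 2: Approximation by local functions.} Fix $X\ge1$. Let $v_X$ be the truncation of $v$ to $n\le X$, and let $\cE\colon S_k(\Gamma(M))\to\mathcal H$ send $F$ to the same truncation of $\lambda_F$. By \eqref{strip}, $\cE$ has norm at most $1+o(1)$. Also $\cE F_k=kv_X+O(1)$. With \eqref{tight} we get
\begin{align}
\|F_k-k\cE^*v_X\|^2&=\|F_k\|^2-2k\operatorname{Re}\langle\cE F_k,v_X\rangle+k^2\|\cE^*v_X\|^2\notag\\
&\le k^2\bigl(\|v-v_X\|^2+o(1)\bigr).\label{approx}
\end{align}

The forms $f^*$ with $f\in\cZ_k$ are orthogonal, as they have distinct systems of Hecke eigenvalues. Define $L_f>0$ by $\|f^*\|^2=kL_f$. Then
\begin{equation}\label{Lf}
\sum_{f\in\cZ_k}L_f\ll k,\qquad\sum_{f\in\cZ_k}L_f^{-1}\ll k .
\end{equation}
The first bound follows from \eqref{tight}, as $k\sum L_f=\|F_k\|^2+\|F_k'\|^2$. The second is Bessel's inequality for the functional $F\mapsto\lambda_F(1,1)$, which has bounded norm by \eqref{strip} and takes the value 1 on each $f^*$.

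We have $\langle f^*,F_k\rangle=1_Y(f)\,kL_f$. By \ref{whit}(b) we also have $\langle f^*,\cE^*v_X\rangle=\Psi_X(u(f))$, where
$$\Psi_X(u)=\E_\gamma\sum_{r^2\le X}\overline{b_\gamma(r)}\prod_\ell w_\ell(\gamma,r;u_\ell)$$
is a continuous function on $\Omega$ independent of $k$. Bessel's inequality and \eqref{approx} give
$$\sum_{f\in\cZ_k}L_f^{-1}\bigl|1_Y(f)L_f-\Psi_X(u(f))\bigr|^2\le k\bigl(\|v-v_X\|^2+o(1)\bigr).$$
By the Cauchy--Schwarz inequality and \eqref{Lf},
\begin{equation}\label{L1}
\limsup_k\frac1k\sum_{f\in\cZ_k}\bigl|1_Y(f)L_f-\Psi_X(u(f))\bigr|\ll\|v-v_X\|,
\end{equation}
with a constant independent of $X$. The right hand side tends to 0 as $X\to\infty$.
\medskip

\noindent{\it Step 3: A zero-one law.} We claim that $\Psi_X$ converges in $L^2(\Omega,\mathbf m)$ to a function $\Psi$ whose zero set has measure 0 or 1.

For $m=\prod\ell^{j_\ell}$ prime to $Np$ put $\chi_m(u)=\prod X_{j_\ell}(u_\ell)$. We have $X_iX_j=\sum_{l=|i-j|}^{i+j}X_l$. So by \ref{planch} the inner products $\langle\chi_m,\chi_{m'}\rangle$ are non-negative, and
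$$\sum_{m,m'}\frac{\langle\chi_m,\chi_{m'}\rangle}{mm'}=\prod_{\ell\nmid Np}\bigl(1+O(\ell^{-2})\bigr)<\infty .$$
Hence for any bounded sequence $(A_m)$ the series $\sum A_m\chi_m/m$ converges unconditionally in $L^2$, with norm $O(\sup|A_m|)$.

Let $\Sigma$ be a finite set of primes containing those that divide $Np$, and let $u_\Sigma$ denote the coordinates $u_\ell$ with $\ell\in\Sigma\cap\mathcal P$. Write $r=r_0m$, with $r_0$ a positive $\Sigma$-unit and $m$ an integer prime to $\Sigma$. The $r_0$ that occur have bounded denominators, so $\sum r_0^{-1/2}<\infty$. By \ref{whit}(b) the functions
$$A_m(u_\Sigma)=\E_\gamma\sum_{r_0}\overline{b_\gamma(r_0m)}\prod_{\ell\in\Sigma}w_\ell(\gamma,r_0m;u_\ell)$$
are holomorphic on a fixed complex neighbourhood of the torus. They and their partial sums are bounded there uniformly in $m$. By dominated convergence $\Psi_X$ tends in $L^2$ to
$$\Psi=\sum_{m\text{ prime to }\Sigma}A_m(u_\Sigma)\,\chi_m/m .$$

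The Laurent coefficients of $\Psi$ in $u_\Sigma$ are functions of the other coordinates, and their $L^2$-norms decay exponentially. So for almost every value of the other coordinates, $\Psi$ is a real analytic function of $u_\Sigma$. Such a function on a connected torus vanishes either identically or only on a null set. As the $\mathbf m_\ell$ are absolutely continuous, the zero set of $\Psi$ is, up to a null set, independent of $u_\Sigma$. This holds for every $\Sigma$, and Kolmogorov's zero-one law proves the claim.
\medskip

\noindent{\it Step 4: Conclusion.} By Lemma \ref{density} and \eqref{Lf},
$$\sum_{f\in Y\cap\cZ_k}L_f\ \ge\ \bigl(\#(Y\cap\cZ_k)\bigr)^2\Big/\sum_{f\in\cZ_k}L_f^{-1}\ \gg\ k .$$
By \eqref{L1} and \ref{planch}, $\int|\Psi_X|\,d\mathbf m$ is therefore bounded away from 0 for large $X$. By Step 3, $\Psi\ne0$ almost everywhere. In the same way $\Psi'\ne0$ almost everywhere.

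On the other hand, for each $f$ one of $1_Y(f)$ and $1_{Y'}(f)$ is zero. So at the point $u(f)$ we have
$$\min(|\Psi_X|,|\Psi_X'|)\le|1_Y(f)L_f-\Psi_X|+|1_{Y'}(f)L_f-\Psi_X'| .$$
Average over $\cZ_k$, let $k\to\infty$, and then let $X\to\infty$. By \eqref{L1} and \ref{planch} we obtain $\int\min(|\Psi|,|\Psi'|)\,d\mathbf m=0$. This is a contradiction.
\end{proof}

\begin{rmk}
Let $\T'$ be the quotient of $\T$ that acts faithfully on a finite Galois stable subset of $\X$. An idempotent of $\T'\otimes\Z_{(p)}$ takes equal values on conjugate forms and on congruent forms. So the theorem shows that $\T'\otimes\Z_{(p)}$ has connected spectrum once the subset is large enough, although $\T'\otimes\Z_p$ is a product of local rings. Mazur's theorem \cite{Ma} concerns the spectrum over all of $\Z$. On the other hand it holds in a single weight and level, and ours does not.
\end{rmk}

\begin{rmk}
The signs at discrete series primes, which appear among the invariants of Galois orbits in \cite{DPT}, do not appear in the theorem. This is because $\X$ contains forms of both parities of weight, with arbitrary character at $p$. We prove nothing about chains with a fixed character, or of level prime to $p$. High powers of $p$ in the level are what allow the balls in the proof of Proposition \ref{trace} to be small.
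\end{rmk}

\section{Serre's conjecture mod \texorpdfstring{$pq$}{pq} up to transitive closure}\label{sec3}

Let $q\ne p$ be a second prime, and let
$$\rho\colon G_\Q\to\GL_2(\overline\F_p),\qquad\rho'\colon G_\Q\to\GL_2(\overline\F_q)$$
be continuous and semisimple. We call the pair $(\rho,\rho')$ {\it modular} if $\rho\cong\rb_{f,p}$ and $\rho'\cong\rb_{f^\sigma,q}$ for some newform $f$ and some $\sigma\in G_\Q$. In other words, both are reductions of one newform at suitable primes of its coefficient field. This is the notion used in the Galois orbit form of Conjecture 1 of \cite{KK}, proposed in the discussion that follows that conjecture.

We say that $\rho$ and $\rho'$ are {\it linked} if there is a sequence
$$\rho=\rho_0,\ \rho_0',\ \rho_1,\ \rho_1',\ \dots,\ \rho_s,\ \rho_s'=\rho'$$
of alternately mod $p$ and mod $q$ representations in which any two neighbours form a modular pair. Then
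$$(\rho,\rho')=\sum_{i=0}^s(\rho_i,\rho_i')-\sum_{i=0}^{s-1}(\rho_{i+1},\rho_i')$$
in the product of the two Grothendieck groups. So a linked pair is an integral linear combination of modular pairs.

\begin{theorem}\label{pq}
Let $p$ and $q$ be distinct odd primes. Let $\rho$ and $\rho'$ be odd, and irreducible on restriction to $G_{\Q(\mu_p)}$ and $G_{\Q(\mu_q)}$ respectively. Assume that
\begin{itemize}
\item $\rho$ is unramified at $q$, and $\rho'$ is unramified at $p$;
\item for each $\ell\ne p,q$ there is a Weil--Deligne representation over $\overline\Q$, unramified for almost all $\ell$, whose $p$-adic and $q$-adic realizations lift $\rho|_{G_{\Q_\ell}}$ and $\rho'|_{G_{\Q_\ell}}$.
\end{itemize}
Then $\rho$ and $\rho'$ are linked. The links can be taken to come from newforms whose types outside $pq$ are Galois conjugate to the given ones.
\end{theorem}
\begin{proof}
We first find a newform $f$ of level prime to $q$, with the given types outside $pq$ and with $\rb_{f,p}\cong\rho$. By \cite{KW} and \cite{Ki}, $\rho$ is modular. By Lemma \ref{count} it comes from a form $f_1$ of weight 2 that is supercuspidal at $p$. This form provides a lift of $\rho|_{G_{\Q_p}}$ that is potentially Barsotti--Tate and not potentially ordinary. At $q$ take an unramified lift, and at the other primes take the given lifts. As $p$ is odd, after unramified twists the determinants of these local lifts are the restrictions of one global character, a finite order character times the cyclotomic character.

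We now use Gee's theorem on lifts of prescribed type (\cite{Ge}, \S3.1). In our situation it says the following. Take a finite set of primes containing $p$ and the primes of ramification. At each of them choose an irreducible component of the space of local lifts with the given determinant and restriction to inertia, at $p$ a non-ordinary potentially Barsotti--Tate one. Then some newform of weight 2, unramified outside the set, lifts $\rho$ and lies on all these components. (The hypothesis (ord) of \cite{Ge} is supplied by $f_1$.) We choose components through our local lifts, with monodromy operator identically zero when it is zero for the lift. On a component with non-zero monodromy operator the newform is special, by temperedness. This gives $f$.

In the same way there is a newform $g$ of level prime to $p$, with the given types outside $pq$ and with $\rb_{g,q}\cong\rho'$. By \eqref{selberg} (see also \cite{We}) there is a newform $h$ of level prime to $pq$ with these types.

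The forms $f$ and $h$ have the same types away from $p$. Join them by a chain as in Theorem \ref{main}. A congruence in the chain does not change the mod $p$ representation. A conjugation $f_i\mapsto f_i^\sigma$ gives the sequence $\rb_{f_i,p},\ \rb_{f_i,q},\ \rb_{f_i^\sigma,p}$, in which neighbours form modular pairs. So we can pass from $\rho$ to $\rb_{h,p}$, and from there to $\rb_{h,q}$. The forms $h$ and $g$ have the same types away from $q$, and Theorem \ref{main} for the prime $q$ takes us from $\rb_{h,q}$ to $\rho'$.
\end{proof}

\noindent{\bf Example:} Let $N$ be squarefree, and let $f$ and $g$ be newforms on $\Gamma_0(N)$ of any weights. This includes the situation in which the weight aspect of the problem is discussed in \cite{KK}. The two forms have the same type at every prime. So Theorem \ref{main} shows directly that $\rb_{f,p}$ and $\rb_{g,q}$ are linked for all primes $p\ne q$, with no hypothesis on their images, through newforms whose levels divide $N$ times a power of $p$.

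\begin{rmk}
Suppose that one attaches invariants $i(\rho)$ and $i'(\rho')$, with values in any set, to mod $p$ and mod $q$ representations, in such a way that $i(\rho)=i'(\rho')$ for all modular pairs. By Theorem \ref{pq} the equality holds for every pair satisfying its hypotheses. So, under the irreducibility assumption, no global obstruction to simultaneous modularity can be found by comparing invariants of this kind.
\end{rmk}

\begin{rmk}
Theorem \ref{pq} falls short of the conjecture of \cite{KK} in three ways. It gives no bound on the number of links, the primes above $p$ and $q$ vary from one link to the next, and the levels may be divisible by $p$ or $q$. For these weaker conclusions the congruence between Serre weights assumed in \cite{KK} is not needed. Passing from a chain to a single newform seems to require information about individual Galois orbits, which our method does not provide.
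\end{rmk}

\end{document}
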